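\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sur}{sur}

\title{Genus embeddings of graphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for all sufficiently large $n$, the genus of every graph on $n$ vertices with minimum degree at least $3n/4$ equals the lower bound given by Euler's formula. For each such $n$, the degree condition cannot be lowered. This answers a question of Mohar and Thomassen. The construction also gives the nonorientable genus of these graphs and the crossing number of $K_n$ in quadratically many surfaces.
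\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple graph on $n\geq 3$ vertices. By Euler's formula, its orientable genus satisfies
$$\gamma(G)\geq\left\lceil\frac{|E|-3n+6}{6}\right\rceil.$$
This \emph{Euler lower bound} is attained by the complete graphs \cite{Ringel} and the octahedral graphs \cite{JR,Sun-Index2}. When $|E|\equiv 3n\pmod 6$, attaining it is the same as triangulating an orientable surface. It has been asked whether a large minimum degree is enough to guarantee this:

\begin{problem}[Mohar and Thomassen \cite{MT}]\label{prob}
Is there a constant $c<1$ such that each graph with $n$ vertices, minimum degree at least $cn$, and $|E|\equiv 3n\pmod 6$ has an orientable triangular embedding?
\end{problem}

The exact results known to us concern specific families of graphs. Let $K(n,t)$ be $K_n$ with a matching of size $t$ removed. Using current graphs, Sun \cite{Sun-Matching} showed that $K(n,t)$ attains the Euler lower bound whenever $6\mid n$. This settles minimum degree $n-2$ for those orders. He also pointed out how little is known when $n$ is odd. Methods based on hypergraph matchings, such as that of Jing and Mohar \cite{JM}, apply to arbitrary dense graphs, but they determine the genus only up to a factor $1+o(1)$. We solve Problem \ref{prob} and locate the threshold exactly:

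\begin{theorem}\label{thm-main}
There is an integer $n_0$ such that the following hold for all $n\geq n_0$.
\begin{enumerate}
\item[(a)] Every graph $G=(V,E)$ on $n$ vertices with minimum degree at least $3n/4$ has genus
$$\gamma(G)=\left\lceil\frac{|E|-3n+6}{6}\right\rceil.$$
\item[(b)] Some graph on $n$ vertices with minimum degree $\lceil 3n/4\rceil-1$ and $|E|\equiv 3n\pmod 6$ has larger genus than its Euler lower bound.
\end{enumerate}
\end{theorem}

Taking $c=\max\{3/4,1-1/n_0\}$ answers Problem \ref{prob} as stated. The theorem also gives the genus of $K(n,t)$ for every large $n$ and every $t$. We do not compute $n_0$, so we do not recover the small cases of Sun's theorem. Some condition on $n$ is needed, since $K(9,4)$ has genus $3$ \cite{SNZ} and Euler lower bound $2$.

Let $cr_g(G)$ be the least number of crossings in a drawing of $G$ in the orientable surface of genus $g$. Kainen \cite{Kainen} observed that $cr_g(G)\geq |E|-(3n-6+6g)$. For $K_n$ with $6\mid n$, Sun \cite{Sun-Matching} proved equality in the $\lceil n/12\rceil$ surfaces just below the genus. We extend this to all large $n$ and a quadratic range of surfaces:

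\begin{theorem}\label{thm-crossing}
There is a constant $c>0$ such that for all sufficiently large $n$, if $t=\binom n2-(3n-6+6g)$ satisfies $0\leq t\leq cn^2$, then $cr_g(K_n)=t$.
\end{theorem}

In particular, Sun's conjecture \cite{Sun-Kainen,Sun-Matching} that Kainen's bound is tight for $n=\lceil(7+\sqrt{1+48g})/2\rceil$ holds for all large $g$, since there $0\leq t<n$.

Our proof builds on work on triangle decompositions. Its outline is the iterative absorption method of Barber, K\"uhn, Lo, and Osthus \cite{BKLO}, in the form given in \cite{Minimalist}. Its deepest ingredient is the fractional stability theorem from Delcourt and Postle's proof of Nash-Williams' conjecture \cite{DP}. Our division into extremal cases is also the one they use, as is the plan of first removing atypical vertices and then using only triangles that cross a cut. The new difficulty is topological: the triangles at each vertex must form a single rotation, and this has to be maintained through every stage, including the absorption.

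Section \ref{sec-complete} shows that a suitable partial embedding can always be completed, using the linear algebra of Section \ref{sec-models}. Theorems \ref{thm-main} and \ref{thm-crossing} are deduced from this in Section \ref{sec-construct}, together with a nonorientable version, Corollary \ref{cor-non}.

\section{Background}

We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless we say otherwise.

Each edge $uv$ of a graph $G$ gives two \emph{arcs} $uv$ and $vu$, and $\vec G$ is the set of all arcs. The directed triangle with arcs $uv,vw,wu$ is written $[u,v,w]$. A \emph{chain} is a real function on arcs, and we identify sets of arcs with their indicator functions. A chain is \emph{balanced} if inflow equals outflow at each vertex. For a weighting $w$ of directed triangles, $\partial w$ is the chain $\sum_T w(T)T$.

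Given a bipartition of the vertices, the \emph{surplus} of a set $D$ of arcs is
$$\sur(D)=\tfrac16\bigl(2\cdot\#\{\text{arcs inside a side}\}-\#\{\text{arcs between the sides}\}\bigr),$$
and $\sur(G)=\sur(\vec G)$. A directed triangle has surplus $0$ if it meets both sides, and $1$ otherwise. If $D$ is balanced and $3$ divides $|D|$, then $\sur(D)$ is an integer, because an even number of arcs cross.

\subsection{Quoted results}

A \emph{fractional triangle decomposition} is a nonnegative weighting of the triangles of a graph in which each edge receives total weight $1$.

\begin{theorem}[Delcourt and Postle {\cite[Theorem 1.6]{DP}}]\label{thm-dp}
For each sufficiently small $\sigma>0$ there is $\eps>0$ with the following property. Suppose that an $n$-vertex graph has minimum degree at least $(3/4-\eps)n$ and no fractional triangle decomposition. Then at least $(1-\sigma)n$ of its vertices have degree at most $(3/4+\sigma)n$, and it has a cut with at least $(1-\sigma)n^2/4$ edges.
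\end{theorem}

For such a cut, the surplus of the graph is at most $\sigma n^2$.

\begin{theorem}[Ehard, Glock, and Joos {\cite[Theorem 1.2]{EGJ}}, special case]\label{thm-egj}
Let $\alpha=1/900$ and let $\Delta$ be large. Consider a $3$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\sqrt\Delta$, and at most $\exp(\Delta^{\alpha^2})$ edges. Given at most $\exp(\Delta^{\alpha^2})$ sets of edges, each of size at least $\Delta^{3/2}$, there is a matching containing $(1\pm\Delta^{-\alpha})|F|/\Delta$ edges of each given set $F$.
\end{theorem}

Besides the inequalities of Chernoff, Hoeffding, and Azuma, we use the following standard facts.
\begin{enumerate}
\item[(F1)] A digraph on $p\geq 2$ vertices with all indegrees and outdegrees at least $p/2$ has a Hamilton cycle \cite{GH}.
\item[(F2)] Every even permutation of a $k$-set is a product of two $k$-cycles \cite{Bertram}.
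\item[(F3)] A $K_5$-free graph with minimum degree greater than $8n/11$ is $4$-colorable \cite{AES}.
\item[(F4)] For fixed $m$, $s$, and $c>0$, and large $n$, every $m$-uniform hypergraph with $n$ vertices and at least $cn^m$ edges contains a complete $m$-partite hypergraph with parts of size $s$ \cite{Erdos}.
\item[(F5)] For fixed $\eps>0$ and large $M$, the maximum cut densities of a graph and of its subgraph induced by $M$ random vertices differ by at most $\eps$, with probability at least $1-M^{-2}$ (see \cite{GGR} and \cite[Chapter 10]{Lovasz}).
\end{enumerate}

\subsection{Partial rotation systems}

A \emph{patch} in $G$ is a set $\cP$ of arc-disjoint directed cycles of length at least $3$, called \emph{faces}. The \emph{link} of a vertex $v$ is the digraph on $N(v)$ with an arc $x\to y$ whenever some face contains the arcs $yv$ and $vx$. It is a disjoint union of directed cycles and paths, where an isolated vertex counts as a path. A path ends at $x$ exactly when $vx$ is uncovered, and starts at $y$ exactly when $yv$ is uncovered. Adding the face $[v,x,y]$ joins the path ending at $x$ to the path starting at $y$.

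A vertex is \emph{open} if its link has no cycle, and \emph{closed} if its link is one spanning cycle. An edge is \emph{fresh} if both of its arcs are uncovered. If $vx$ is fresh, then $x$ is isolated in the link of $v$.

Suppose that $\cP$ covers all arcs. Gluing a disk to each face gives a closed orientable surface, possibly disconnected, in which $v$ appears once for each cycle of its link. Hence
\begin{equation}\label{eq-parity}
\#\{\text{link cycles}\}-|E|+|\cP|\quad\text{is even.}
\end{equation}
If all vertices are closed, then the links form a rotation system for an orientable embedding of $G$ whose faces are the members of $\cP$.

\begin{lemma}\label{lem-patch}
\begin{enumerate}
\item[(a)] Adding a triangle with at least two fresh edges leaves open vertices open.
\item[(b)] Let $x$ be open, with link paths $Q_i$ from $b_i$ to $a_i$, where $i\in\Z_p$ and $p\geq3$. If each $a_ib_{i+1}$ is a fresh edge, then adding all the triangles $[x,a_i,b_{i+1}]$ closes $x$ and leaves the other open vertices open.
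\item[(c)] Let $1/N\ll\zeta<1$. On a set of $N$ open vertices, let $D$ be a set of uncovered arcs with at most $\zeta N$ at each vertex, and let $J$ be a graph of fresh edges containing no arc of $D$. Suppose that each $uv\in D$ has a list of at least $10\sqrt\zeta N$ common neighbors in $J$. Then each $uv\in D$ can be covered by a triangle $[u,v,w]$ with $w$ from its list, so that all vertices stay open and at most $4\sqrt\zeta N$ edges of $J$ are used at each vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), each new link arc joins two different vertices, one of which was isolated. In (b), the edges $a_ib_{i+1}$ are distinct because $p\geq3$, so each has just one arc covered. Thus each new link arc at a vertex other than $x$ is the first or last arc of a path.

For (c), proceed greedily using (a), and stop choosing a vertex as $w$ once it has been chosen $\sqrt\zeta N$ times. This excludes at most $\sqrt\zeta N$ vertices and gives the stated degree bound. Edges already used at $u$ and $v$ exclude at most $8\sqrt\zeta N$ more.
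\end{proof}

\section{Models}\label{sec-models}

A \emph{scheme} on a vertex set is a partition into \emph{classes}, together with a rule saying which pairs are \emph{legal} and which triples are \emph{admissible}. We use three kinds of schemes.
\begin{enumerate}
\item[I.] There is one class. All pairs are legal and all triples are admissible.
\item[II.] There are two classes $A$ and $B$, called \emph{sides}. All pairs are legal. A triple is admissible if it meets both sides.
\item[III.] There are four classes, forming sides $A=A_1\cup A_2$ and $B=B_1\cup B_2$. Each side is either a \emph{bipartite side}, where pairs inside a class are illegal, or a \emph{clique side}, where pairs between its two classes are illegal. All other pairs are legal. A triple is admissible if it meets both sides and contains no illegal pair.
\end{enumerate}
An $n$-vertex graph $H$ with a scheme is an \emph{$(\eps,\beta)$-model} if all its edges are legal and it satisfies the condition for its kind:
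\begin{enumerate}
\item[I.] The minimum degree is at least $(3/4-\eps)n$, and $\sur(H)\geq\beta n^2$ for every bipartition.
\item[II.] The sides have size $(1/2\pm\eps)n$. Each vertex has $(1/4\pm\eps)n$ neighbors on its own side and at most $\eps n$ nonneighbors on the other. Any two vertices of $A$ are joined by at least $\beta n^3$ walks of length $4$ in $H[A]$.
\item[III.] The classes have size $(1/4\pm\eps)n$, and each vertex is in at most $\eps n$ legal pairs that are not edges.
\end{enumerate}

An \emph{apex} of a legal pair $u,v$ is a common neighbor $w$ such that $\{u,v,w\}$ is admissible. The \emph{type} of an arc or directed triangle records the classes of its vertices. For $1/n\ll\eps\ll\beta$, models have the following properties.
\begin{enumerate}
\item[(M1)] The minimum degree is at least $(3/4-O(\eps))n$. Each legal pair $u,v$ has at least $(2/3-O(\eps))d(u)$ apexes. In kinds II and III it has $(1/2\pm O(\eps))n$ apexes.
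\item[(M2)] Each legal type of arc occurs $\Omega(n^2)$ times, and each admissible type of triangle occurs $\Omega(n^3)$ times.
\item[(M3)] Deleting a subgraph of maximum degree $O(\eps n)$ leaves an $(O(\eps),\beta/2)$-model.
\item[(M4)] Let $1/M\ll\eps',\beta$, and let $S$ be a random $M$-set containing a given set of at most $10$ vertices. With probability at least $1-1/M$, the graph $H[S]$ is an $(\eps+\eps',\beta/2)$-model.
\end{enumerate}
The first three follow directly from the definitions. For (M4), apply Azuma's inequality to the class sizes, the number of edges, and the degrees and walk counts of the sampled vertices, and apply (F5) to the surplus.

For a chain $z$, let $\tau(z)$ be the vector listing its sum over each type of arc. Let $\Lambda$ and $\Lambda_\R$ be the integer and real spans of the vectors $\tau(T)$, where $T$ ranges over admissible directed triangles. A balanced chain $z$ on legal arcs is \emph{divisible} if it is integral and $\tau(z)\in\Lambda$, and \emph{fractionally divisible} if $\tau(z)\in\Lambda_\R$.

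\subsection{Integer combinations of triangles}

\begin{lemma}\label{lem-lattice}
Let $1/n\ll\eps\ll\beta$. In an $(\eps,\beta)$-model $H$ on $n$ vertices, every divisible chain is an integer combination of admissible directed triangles.
\end{lemma}
\begin{proof}
By duality, it is enough to show that if $f\colon\vec H\to\R/\Z$ sums to zero on every admissible triangle, then it sums to zero on every divisible chain. We show that $f$ is the sum of a \emph{gradient} $uv\mapsto g(u)-g(v)$ and a function of the type of the arc. The gradient vanishes on balanced chains, and the second function then vanishes on $\Lambda$ by (M2).

\emph{Kind I.} Put $s(uv)=f(uv)+f(vu)$. In a $K_4$ on $a,b,c,d$, we have
$$[a,b,c]+[b,a,d]-[c,d,b]-[d,c,a]=ab+ba-cd-dc,$$
so opposite edges have the same value of $s$. Call a triangle \emph{uniform} if $s$ is constant on it. Then every triangle in a $K_5$ is uniform, and if one triangle of a $K_4$ is uniform, then all four are. The graph $H$ contains a $K_5$. Otherwise it is $4$-partite by (F3), its parts have size $(1/4\pm3\eps)n$, and grouping them in pairs gives surplus $O(\eps n^2)$.

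Suppose that an edge $ab$ lies in a uniform triangle, and consider the graph induced on $N(a)\cap N(b)$. If it is connected, then all triangles on $ab$ are uniform. If it is disconnected, then each component has at most $(1/4+\eps)n$ vertices and minimum degree at least $(1/4-3\eps)n$. So each component contains a triangle, which forms a $K_5$ with $a$ and $b$, and again all triangles on $ab$ are uniform. Since $H$ and its vertex neighborhoods are connected, $s$ is constant. Adding the two orientations of a triangle gives $3s=0$. Thus $f'=f-2s$ satisfies $f'(vu)=-f'(uv)$ and vanishes on triangles.

Suppose that $f'$ has nonzero sum on a closed walk $v_1v_2v_3v_4$. Then these vertices have no common neighbor. Let $Y_i$ be the set of common neighbors of the three vertices other than $v_i$. These sets are disjoint and have size at least $(1/4-3\eps)n$. For $y\in Y_3$, the closed walk $yv_2v_3v_4$ has the same nonzero sum, so $y$ has no neighbor in $Y_1$. Likewise, there are no edges between $Y_2$ and $Y_4$. By the minimum degree, each vertex of $Y_i$ has only $O(\eps n)$ nonneighbors outside $Y_{i+2}$. So the bipartition with side $Y_1\cup Y_3$ has surplus $O(\eps n^2)$, a contradiction.

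In a longer closed walk, replace $v_1v_2v_3v_4$ by $v_1wv_4$, where $w$ is adjacent to $v_1,v_3,v_4$. This does not change the sum. By induction, $f'$ vanishes on all closed walks, so it is a gradient.

\emph{Kinds II and III.} Let $a,a'$ lie in the same class of $A$. We claim that $f(ab)-f(a'b)$ is the same for all their common neighbors $b\in B$. Given two such vertices $b,b'$, there is a walk $a=a_0,a_1,\dots,a_4=a'$ in $H[A]$ whose vertices are all adjacent to both. The triangles $[a_1,a_0,b]$ and $[a_1,a_2,b]$ give
$$f(a_0b)-f(a_2b)=f(a_1a_2)-f(a_1a_0).$$
The same holds for $b'$, and likewise for the second half of the walk. This proves the claim.

Any three vertices of $A$ have a common neighbor in $B$. So after subtracting a gradient, $f(ab)$ depends only on $b$ and the class of $a$. After subtracting another, $f(ab)=0$ whenever $a$ is in the first class of $A$. In kind III, the same argument with the sides exchanged and the arcs reversed shows that, for $b,b'$ in one class, $f(ab)-f(ab')$ does not depend on $a$. It is therefore zero. So in both kinds, $f$ depends only on the type on arcs from $A$ to $B$.

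Now let $a,a'$ be neighbors of $b\in B$ in one class of $A$. Triangles $[b'',b,a]$ and $[b'',b,a']$ with $b''\in B$ show that $f(ba)=f(ba')$. Similarly, triangles $[a,a'',b]$ and $[a,a'',b']$ with $a''\in A$ show that $f(ba)=f(b'a)$ when $b,b'$ are neighbors of $a$ in one class of $B$. Hence $f$ depends only on the type on arcs from $B$ to $A$. Finally, each arc inside a side has an apex in the first class of the other side, so the same holds for these arcs.
\end{proof}

\subsection{Fractional combinations of triangles}

The next proof averages over random cones, a standard device in the study of filling inequalities.

\begin{lemma}\label{lem-fill}
Let $1/n\ll\eps,1/K\ll\beta$. In an $(\eps,\beta)$-model on $n$ vertices, every fractionally divisible chain $r$ equals $\partial\phi$ for some real weighting $\phi$ of admissible triangles with $\|\phi\|_\infty\leq K\|r\|_\infty/n$.
\end{lemma}
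\begin{proof}
Here implicit constants may depend on $\beta$. Assume that $\|r\|_\infty=1$. By (M2), we may subtract the boundary of a weighting of size $O(1/n)$ that is constant on each type, so that $\tau(r)=0$ and $\|r\|_\infty=O(1)$.

For vertices $u,h$ in the same class, let $P(u,h)$ be the random chain $ux-hx$, where $x$ is a uniformly random common neighbor. For an arc $e=uv$, independently and uniformly choose an arc $u'v'$ of the same type, a vertex $h$ in the class of $u$, and a vertex $k$ in the class of $v$. Put
$$c_e=\bigl(uv-P(u,h)+P(v,k)\bigr)-\bigl(u'v'-P(u',h)+P(v',k)\bigr).$$
This chain is balanced and $\tau(c_e)=0$. The expectation of the first bracket has the form $uv-p(u)+p(v)$, and the expectation of the second depends only on the type of $e$. Since $r$ is balanced and $\tau(r)=0$, we get $\sum_e r(e)\,\E c_e=r$.

The chain $c_e$ involves $u$, $v$, and eight random vertices, which take any given values with probability $O(n^{-8})$. Extend these vertices to a random $M$-set $S$, conditioned on Lemma \ref{lem-lattice} applying to the subgraph induced on $S$. By (M4), for a suitable $M=M(\beta)$, the condition has probability at least $1/2$. Then $c_e=\partial\phi_e$, where $\phi_e$ is supported on triangles in $S$. As there are only boundedly many possibilities for this subgraph and chain, we can take $\|\phi_e\|_\infty=O(1)$.

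Put $\phi=\sum_e r(e)\,\E\phi_e$. For a fixed triangle $T$ and $j\in\{1,2,3\}$, there are $O(n^{j-1})$ arcs $e$ that miss exactly $j$ vertices of $T$. For each of them, $T\subseteq S$ with probability $O(n^{-j})$. Hence $\phi(T)=O(1/n)$.
\end{proof}

\begin{lemma}\label{lem-frac}
Let $1/n\ll\eps,1/C\ll\beta$. In an $(\eps,\beta)$-model $H$ on $n$ vertices, every fractionally divisible chain $t$ with $\|t-\vec H\|_\infty\leq\eps$ equals $\partial w$ for some weighting $w$ of admissible triangles with $0\leq w\leq C/n$.
\end{lemma}
\begin{proof}
Take $K$ from Lemma \ref{lem-fill}, and choose $1/M\ll c,1/K$ with $c\ll\beta$. It is enough to find $w_0$ with $c/n\leq w_0\leq(M+c)/n$ on every admissible triangle and $\partial w_0=1\pm(O(\eps)+2/M)$ on every arc. Indeed, Lemma \ref{lem-fill} then writes $t-\partial w_0=\partial\phi$ with $|\phi|\leq c/n$, and we take $w=w_0+\phi$. In kinds II and III, the constant $w_0=2/n$ works by (M1).

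In kind I, let $p_e=1-ct_e/n$, where $t_e$ is the number of triangles on the edge $e$. Choose a random $M$-set $S$, and form $H_S$ by keeping each edge $e$ of $H[S]$ with probability $p_e$. Condition on a given edge being in $H_S$. By (M4), with probability at least $1-2/M$, the graph $H_S$ has minimum degree at least $(3/4-3c)M$ and surplus at least $\beta M^2/4$ for every bipartition. It then has a fractional triangle decomposition by Theorem \ref{thm-dp}.

Let $w_S$ be such a decomposition if one exists, and zero otherwise. Let $w_1$ be $\E w_S$ divided by the probability that $S$ contains a given pair. Then $w_1\leq M/n$, and the weight on each edge $e$ is between $p_e-2/M$ and $p_e$. Give both orientations of each triangle the weight $w_0=w_1+c/n$.
\end{proof}

\section{Completing a patch}\label{sec-complete}

Call a patch \emph{complete} if it covers all arcs and every vertex is closed, except possibly one whose link consists of two cycles. In our applications, \eqref{eq-parity} will rule out the exception.

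\begin{theorem}\label{thm-complete}
Let $1/n\ll\eps\ll\beta$. Let $\cP$ be a patch in which the vertices of an $n$-set $U_0$ are open and all other vertices are closed. Let $H$ be an $(\eps,\beta)$-model on $U_0$ whose edges are fresh. Suppose that the set $D$ of uncovered arcs is divisible, and that each vertex is on at most $\eps n$ arcs of $D\setminus\vec H$. Then $\cP$ can be extended by triangles to a complete patch.
\end{theorem}

\subsection{The absorber}

For a model $F$, let $F[s]$ be obtained by replacing each vertex by $s$ copies, one of which is the vertex itself. Copies inherit classes and adjacencies.

\begin{lemma}\label{lem-absorb}
Let $F$ be an $(\eps,\beta)$-model on a set $U$, where $1/s\ll1/|U|\ll\eps\ll\beta$. There is a patch $\cA$ of admissible triangles in $F[s]$ that uses no edge of $F$, leaves every vertex open, and has the following property.

Let $\cP\supseteq\cA$ be a patch in a graph containing $F[s]$, in which the vertices of $U$ are open and all others are closed. Suppose that its set $L$ of uncovered arcs is an integer combination of admissible triangles of $F$. Then replacing some triangles of $\cA$ by other triangles turns $\cP$ into a complete patch.
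\end{lemma}
\begin{proof}
We will arrange that the link of each $u\in U$ in $\cA$ has a single nontrivial path. The \emph{configuration} of $\cP$ consists of $L$, the start and end of each link path at each $u\in U$, and a mark on the link path at $u$ that contains the path from $\cA$. All of these starts and ends lie in $U$, and each $u$ has at least one path. So the number of possible configurations is bounded in terms of $|U|$.

We build one gadget for each configuration. A \emph{new} vertex is a copy not used so far in any gadget. Only boundedly many will be needed.

\emph{Step 1: a trade.} Write $L$ as a sum of \emph{black} admissible triangles minus a sum of \emph{white} ones, with repetitions allowed. Suppose that a white triangle $[x,y,z']$ has $x,y\in U$. Then there is also a black triangle $[x,y,z]$. If $z=z'$, delete both. Otherwise, take new copies $x_1,y_1$ of $x,y$, and replace the two triangles by
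\begin{align*}
\text{black: }&[x,y_1,z],\ [x_1,y,z],\ [x_1,y_1,z'],\\
\text{white: }&[x_1,y_1,z],\ [x,y_1,z'],\ [x_1,y,z'].
\end{align*}
The difference is still $L$. There is one fewer white occurrence of $xy$, and each of the seven new edges is in exactly one white triangle. Repeat this until no white triangle has an arc inside $U$. Then replace each black triangle $[x,y,z]$ inside $U$, using new copies, by
\begin{align*}
\text{black: }&[x,y,z_1],\ [x,y_1,z],\ [x_1,y,z],\ [x_1,y_1,z_1],\\
\text{white: }&[x_1,y_1,z],\ [x_1,y,z_1],\ [x,y_1,z_1].
\end{align*}
Now the white triangles are edge-disjoint and avoid the edges of $F$. The black triangles partition the union of $L$ and the white arcs, and each has at most one arc in $L$.

\emph{Step 2: a permutation at each vertex.} Let $v$ be a vertex of the trade, with white link arcs $x_j\to y_j$ for $1\leq j\leq k$. These $2k$ vertices are distinct. Reserve two new neighbors $x_0,y_0$ of $v$. In Step 4 we will make the link of $v$ in the gadget into one path $Q_v$ from $y_0$ to $x_0$.

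Imagine deleting the arcs and interior vertices of $Q_v$ from the link of $v$ in $\cP$, and then inserting the black link arcs. If $v\notin U$, the result consists of a path from $x_0$ to $y_0$ and arcs $x_j\to y_{j'}$ with $j,j'\geq1$.

If $v\in U$, the deletion splits the marked path into a path ending at $y_0$ and a path starting at $x_0$. Since a black triangle has at most one arc in $L$, each start in $U$ is entered by a black link arc from some $x_j$, and each end in $U$ is left by a black link arc to some $y_j$.

In both cases we obtain no cycles, only paths from $x_j$ to $y_{\theta_v(j)}$. Here $\theta_v$ is a permutation of $\{0,\dots,k\}$ that is determined by the trade and the configuration. Call $v$ \emph{odd} if $\theta_v$ is odd.

\emph{Step 3: correcting signs.} Let $[a,b,c]$ be an admissible triangle of $F$. Take copies $x,x'$ of $a$, and copies $b_j$ of $b$ and $c_j$ of $c$ for $j\in\Z_h$. For distinct $d,d'\in\Z_h$, let $S(x,x';d,d')$ consist of the white triangles
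$$[x,b_j,c_{j+d}],\quad[x',b_j,c_{j+d'}]\qquad(j\in\Z_h),$$
together with the black triangles obtained by exchanging $x$ and $x'$. Both colors cover the same arcs. When the $b_j$ and $c_j$ are new, adding this to the trade multiplies each affected $\theta_v$ by a disjoint permutation. This permutation is a transposition at each $b_j$ and $c_j$, and a shift of $\Z_h$ by $\pm(d-d')$ at $x$ and $x'$.

With $h=3$ and all vertices new, $S(x,x';0,1)$ creates three odd copies of $b$, three odd copies of $c$, and no other odd vertices. The graph $F$ is connected and each of its edges is in an admissible triangle. So we can arrange that all vertices of $F$ but one have an even number of odd copies.

Next, let $x,x'$ be two odd copies of the same vertex, and take $h=6$. Add both $S(x,x';0,1)$ and $S(x'',x''';2,4)$, using the same new vertices $b_j,c_j$ and new vertices $x'',x'''$. These are edge-disjoint. They change the signs at $x$ and $x'$, and all the new vertices are even. Repeating this leaves at most one odd vertex.

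By (F2), for each even vertex $v$ there is a cyclic permutation $\nu_v$ of $\{0,\dots,k\}$ such that $\nu_v\theta_v$ is also cyclic. For an odd vertex, apply (F2) to the product of $\theta_v$ and a transposition. This gives a cyclic $\nu_v$ such that $\nu_v\theta_v$ has two cycles.

\emph{Step 4: joining paths.} Start with the patch of white triangles. To join a link path at $v$ ending at $y$ to another one starting at $x$, add $[v,y,w]$ and $[v,w,x]$, where $w$ is a new common apex of $vy$ and $vx$. Such an apex exists by (M1). This creates a path in the link of $w$ and lengthens one path at each of $x$ and $y$. It joins no other paths and uses no edge of $F$.

For each vertex $v$ of the trade in turn, and each $j\in\{0,\dots,k\}$, join the path containing $y_j$ to the path containing $x_{\nu_v(j)}$. Since $\nu_v$ is cyclic, this produces a single path $Q_v$ from $y_0$ to $x_0$. The white triangles and these joining triangles form the gadget. Finally, at each $u\in U$, join the paths $Q_u$ of the different gadgets into one path. The resulting patch is $\cA$.

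Given $\cP$, take the gadget for its configuration and replace the white triangles by the black ones. All arcs are now covered. At a vertex $v$ of the trade, the link consists of paths from $x_j$ to $y_{\theta_v(j)}$ and from $y_j$ to $x_{\nu_v(j)}$, so it has as many cycles as $\nu_v\theta_v$. No other link changes.
\end{proof}

\subsection{Closing the other vertices}

\begin{proof}[Proof of Theorem \ref{thm-complete}]
Choose constants with $1/n\ll1/m\ll\eta\ll\rho\ll\mu\ll\eps$. In this proof, ``model'' means $(O(\eps),\Omega(\beta))$-model, and $D$ is always the current set of uncovered arcs. Until the last step we add only admissible triangles, so $D$ remains divisible.

\emph{Preparation.} The space $\Lambda_\R$ is invariant under reversing arcs. So the average of $\tau(D)$ and its reverse is a symmetric vector in $\Lambda_\R$. By (M2), each of its coordinates is within a factor $1+O(\eps)$ of the corresponding coordinate of $\tau(\vec H)$. Delete edges from $H$ at random, with probability $O(\eps)$ depending on their type, so that $\tau(\vec H)$ is within $o(n^2)$ of a multiple of this vector. Then $H$ is still a model, and $D\setminus\vec H$ has maximum degree $O(\eps n)$.

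Choose random nested sets $U_0\supset U_1\supset\dots\supset U_\ell$ of sizes $n_i$, where $n_{i+1}=\lfloor\mu n_i\rfloor$ and $m\leq n_\ell\leq2m/\mu$. Put $H_i=H[U_i]$. For $i<\ell$, form $R_i$ by selecting each edge of $H$ between $U_i\setminus U_{i+1}$ and $U_{i+1}$ independently with probability $\rho$. Put
$$P_i=R_i\cup H_{i+1},\qquad J_i=H_i-P_i,$$
with $P_\ell$ empty. For $x\in U_i\setminus U_{i+1}$, let $N_x$ be its neighborhood in $R_i$. By (M1), (M4), and concentration, the following hold for all $i<\ell$ with probability $1-O(1/m)$.
\begin{enumerate}
\item[(V1)] $H_i$ and $H_{i+1}$ are models. The graphs $R_i$ and $P_i$ have maximum degrees at most $2\rho n_i$ and $2\mu n_i$, respectively. The vector $\tau(\vec P_i)$ is within $\eta n_i^2$ of a symmetric vector in $\Lambda_\R$.
\item[(V2)] Each legal pair in $U_i$ has at least $\rho^2n_{i+1}/3$ apexes in the graph $R_i\cup J_{i+1}$.
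\item[(V3)] For distinct $x,x'\in U_i\setminus U_{i+1}$, we have $|N_x|\geq\rho n_{i+1}/2$ and $|N_x\cap N_{x'}|\leq2\rho^2n_{i+1}$. Each $a\in N_x$ has at least $0.65|N_x|$ neighbors $b\in N_x$ in $J_{i+1}$ such that $\{x,a,b\}$ is admissible.
\end{enumerate}
For the last part of (V1), note that $\E\tau(\vec P_i)$ is a multiple of $\tau(\vec H)$.

Take $s$ large enough for Lemma \ref{lem-absorb}. With probability $1-o(1)$, the graph $H_\ell$ extends to a copy of $H_\ell[s]$ in $H$ that respects classes. Otherwise, a positive proportion of all $n_\ell$-tuples would fail to extend while inducing the same labeled graph with the same classes. Applying (F4) to these tuples would then extend some of them.

Choose this copy as a function of $U_\ell$. With probability $1-o(1)$, its vertices outside $U_\ell$ avoid every $U_i$ with $n_i\leq\sqrt n$. Fix an outcome with all of these properties. Add the patch $\cA$ of Lemma \ref{lem-absorb} to $\cP$, and delete its edges from $H$. All vertices of $U_0$ stay open, since these edges were fresh. The deletion does not affect $H_i$ when $n_i\leq\sqrt n$. Elsewhere it removes a bounded number of edges, which is negligible in (V1)--(V3).

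We now extend the patch in stages, maintaining the following at stage $i$:
\begin{quote}
The vertices of $U_i$ are open and all others are closed. The edges of $P_i$ are fresh, and at most $\eps n_i$ edges of $H_i$ at each vertex are not fresh. If $i\geq1$, then $D\subseteq\vec H_i$.
\end{quote}
This holds for $i=0$. When it holds for $i=\ell$, Lemmas \ref{lem-lattice} and \ref{lem-absorb} finish the proof. So assume that it holds for some $i<\ell$, and write $N=n_i$ and $D'=D\setminus\vec P_i$.

\emph{Step 1: a fractional covering of $D'$.} The fresh edges of $J_i$ form a model $F$, and $D'\setminus\vec F$ has maximum degree $O(\eps N)$. For each arc of $D'\setminus\vec F$, spread weight $1$ evenly over the triangles that it forms with its apexes in $F$. Subtracting the resulting boundary from $D'$ leaves a balanced chain $t$ on $\vec F$ with values $1-O(\eps)$.

We have $\tau(t)+\tau(\vec P_i)\in\Lambda_\R$. So by (V1), adding a symmetric chain with values $O(\eta)$, constant on each type, makes $t$ fractionally divisible. Apply Lemma \ref{lem-frac}. Altogether, we obtain weights $0\leq w\leq C/N$ on admissible triangles in $D'$ with $\partial w=1\pm O(\eta)$ on $D'$, where $C=C(\beta)$. Each triangle of positive weight has at least two fresh edges.

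\emph{Step 2: covering most of $D'$.} Let $k=\lceil1/\eta\rceil$. Give each path in each link an independent uniform label in $\Z_k$. A triangle of positive weight joins two different link paths at each of its vertices. Call it \emph{increasing} if, at all three vertices, the second label is one more than the first. Select each increasing triangle $T$ independently with probability $k^3w(T)\sqrt N$.

For an arc $uv$, condition on the labels of the path ending at $v$ in the link of $u$ and the path starting at $u$ in the link of $v$. The triangles $T$ on $uv$ are then selected independently, with probabilities $w(T)\sqrt N$. So with high probability, every arc of $D'$ is in $(1\pm O(\eta))\sqrt N$ selected triangles.

Regard the selected triangles as a hypergraph on $D'$. Its codegrees are at most $1$. Apply Theorem \ref{thm-egj} to the sets of triangles through each vertex. This gives arc-disjoint increasing triangles that cover all but $O(\eta N)$ arcs of $D'$ at each vertex.

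Discard each of these triangles that joins label $0$ to label $1$ at some vertex. With high probability, for every $v$, the link of $v$ has $O(N/k)$ paths with label $0$, and $v$ lies on a path with label $0$ or $1$ in $O(N/k)$ other links. So only $O(\eta N)$ triangles at each vertex are discarded. Add the rest to the patch. A link cycle would have to pass from label $0$ to label $1$, so all vertices of $U_i$ stay open.

\emph{Step 3: covering the rest of $D'$.} By (V2) and Lemma \ref{lem-patch}(c), we can cover the remaining arcs of $D'$ by admissible triangles, using $O(\sqrt\eta N)$ edges of $R_i\cup J_{i+1}$ at each vertex. Now $D\subseteq\vec P_i$.

\emph{Step 4: closing $U_i\setminus U_{i+1}$.} Take the vertices $x\in U_i\setminus U_{i+1}$ in turn. The link paths of $x$ start and end in $N_x$, and all but $O(\sqrt\eta N)$ vertices of $N_x$ are isolated in the link. Suppose that
\begin{quote}
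$(*)$ the earlier closings have used at most $|N_x|/100$ edges from any one vertex into $N_x$.
\end{quote}
Form a digraph on the $p$ link paths of $x$. It has an arc from $Q$ to $Q'$ when the end $a$ of $Q$ and the start $b$ of $Q'$ form a fresh edge of $J_{i+1}$ with $\{x,a,b\}$ admissible. By (V3), its indegrees and outdegrees are at least $0.63p$.

A Hamilton cycle uses at most two edges of $J_{i+1}$ at each vertex. So repeated use of (F1) gives $h=\lceil\rho n_{i+1}/50\rceil$ Hamilton cycles that use disjoint sets of edges. Choose one uniformly at random, and close $x$ by Lemma \ref{lem-patch}(b).

To verify $(*)$, fix $x'$ and a vertex $a$. The closing of an earlier vertex $x$ can use an edge from $a$ into $N_{x'}$ only if $a\in N_x$, which holds for at most $2\rho N$ vertices $x$. It then uses at most two such edges. Given the past, it uses one with probability at most $|N_x\cap N_{x'}|/h\leq100\rho$. By comparison with a binomial variable, the total is at most $800\rho^2N\leq|N_{x'}|/100$, except with probability exponentially small in $N$. So with positive probability, $(*)$ never fails.

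We have used at most $4\rho N+O(\sqrt\eta N)\leq\eps n_{i+1}$ edges of $H_{i+1}$ at each vertex, and none of $P_{i+1}$. This establishes stage $i+1$.
\end{proof}

\section{The constructions}\label{sec-construct}

Let $G=(V,E)$ have $n$ vertices and minimum degree at least $3q$, where $q=n/4$ and $n$ is large. Choose $r\in\{0,\dots,5\}$ with $|E|+r\equiv3n\pmod6$. We will build a patch that satisfies the hypotheses of Theorem \ref{thm-complete} and consists of triangles and one \emph{first face} of length $3+r$.

This proves Theorem \ref{thm-main}(a). Indeed, the completed patch has
$$n-|E|+|\cP|=n-(|E|+r)/3,$$
which is even, so every vertex is closed by \eqref{eq-parity}. The resulting embedding has genus $(|E|+r-3n+6)/6$, which is the Euler lower bound.

Given a model in $G$, use (M2) and (F4) to find a copy of $K_{9,9,9}$ in it whose parts are each inside a class and whose triangles are admissible. Number the parts $1,2,3$. The first face is a cycle in this copy whose sequence of parts is
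$$123,\quad1213,\quad12123,\quad123123,\quad1213123,\quad\text{or}\quad12123123.$$
It has at most $(r+7)/3$ arcs between any two parts. So its surplus is less than $1$ for any bipartition that keeps each part together and separates some two of them. Once it has been added, the set $D$ of uncovered arcs has size divisible by $3$, and all its surpluses are integers. Adding triangles preserves this.

For a bipartition $(A,B)$ of $V$, let $\bar d(v)$ count the nonneighbors of $v$ on the other side, and put $b(v)=\frac13(d(v)-3q)+\bar d(v)\geq0$. Counting edges gives
\begin{equation}\label{eq-sur}
\sur(G)=\frac13\sum_v(d(v)-3q)+\frac14(|A|-|B|)^2+\frac12\sum_v\bar d(v).
\end{equation}
In particular, $\sur(G)\geq\frac12\sum_vb(v)$, and for every $Y\subseteq V$,
\begin{equation}\label{eq-budget}
\sur(G)\geq\sum_{v\in Y}(b(v)-|Y|).
\end{equation}

\subsection{The structure of $G$}

Choose constants $1/n\ll\beta_1\ll\beta_2\ll1$. Suppose first that $\sur(G)\geq\beta_1n^2$ for every bipartition. Then $G$ is a model of kind I, where divisibility just means that $D$ is balanced and $3$ divides $|D|$. The first face alone is the required patch. In the other case we use the following description.

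\begin{lemma}\label{lem-structure}
Suppose that $\sur(G)<\beta_1n^2$ for some bipartition. Then there are constants $1/n\ll\xi\ll\eps\ll\beta$, a set $X$ of at most $\xi n$ vertices, and a scheme of kind II or III on $V\setminus X$ with the following properties.
\begin{enumerate}
\item[(a)] The legal edges of $G-X$ form an $(\eps,\beta)$-model, and each vertex is on at most $\eps n$ illegal edges.
\item[(b)] The classes have size $2q\pm\xi n$ in kind II, and $q\pm\xi n$ in kind III.
\item[(c)] In kind III, each vertex of $X$ has at least $\eps n/10$ neighbors in each class.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq-sur}, the sides have size $2q\pm\sqrt{\beta_1}n$, and at most $2\sqrt{\beta_1}n$ vertices have $b(v)>\sqrt{\beta_1}n$. Deleting those vertices leaves a graph that satisfies the size and degree conditions of kind II with parameter $O(\sqrt{\beta_1})$. If one of its sides satisfies the condition on walks with $\beta=\beta_2$, we are done, taking $\sqrt{\beta_1}\ll\xi\ll\eps\ll\beta_2$.

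Otherwise, let $o(1)$ denote quantities that tend to zero with $\beta_2$, and let $\approx$ denote equality up to $o(n)$ vertices. In the graph induced on either side, two vertices are joined by $o(n^3)$ walks of length $4$. Their neighborhoods $N,N'$ in that graph satisfy
$$\sum_xd(x,N)\,d(x,N')=o(n^3).$$
By the Cauchy--Schwarz inequality, this sum is $\Omega(|N\cap N'|^2n)$. So $N$ and $N'$ partition the side up to $o(n)$ vertices. It follows that almost every $x$ has $N(x)\approx N$ or $N(x)\approx N'$ within the side. Let $Y$ be the set where the former holds. Since adjacency is symmetric, almost every $x\in N$ has $N(x)\approx Y$, so $Y\approx N$ or $Y\approx N'$. Thus, up to $o(n^2)$ pairs, the side induces two cliques or a complete bipartite graph.

Hence $G$ differs in $o(n^2)$ pairs from the graph of all legal pairs in a scheme of kind III with classes of size $q\pm1$. Choose new constants with $\beta_2\ll\xi\ll\eps\ll\beta=1$. Let $X$ consist of the vertices with more than $\eps n/5$ neighbors in every class. By the minimum degree, each other vertex has at most $\eps n/5$ neighbors in exactly one class $C$, and at most $\eps n/5+O(1)$ nonneighbors outside $C$. Move it to the class whose pairs with $C$ are illegal. Only $o(n)$ vertices are moved or placed in $X$, so (a)--(c) hold.
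\end{proof}

It remains to close the vertices of $X$, cover the illegal edges, and make $D$ divisible. In doing so we will keep all other vertices open and use $O(\sqrt\eps n)$ edges of $G-X$ at each vertex. Theorem \ref{thm-complete} then applies to the fresh legal edges of $G-X$. Closing one vertex of $X$ uses at most two edges of $G-X$ at each vertex, so all the closings together use $O(\xi n)$. They are carried out by the following lemma.

\begin{lemma}\label{lem-word}
Let $x\in X$ be open, with its link paths sorted into at most four groups. Take a cyclic word in which each group appears as many times as it has members. Suppose that whenever two groups are consecutive in the word, one of them has at least $q/20$ members, and each endpoint of a path in either group is joined by fresh edges to all but $O(\eps n)$ endpoints in the other. Then $x$ can be closed as in Lemma \ref{lem-patch}(b), with the groups of its paths following the word.
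\end{lemma}
\begin{proof}
Arrange the paths according to the word, with as few bad junctions as possible. Here a junction is bad if the required edge is missing or not fresh. At a bad junction, take the path $Q$ that is in a large group. All but $O(\eps n)$ paths $Q'$ in that group fit between the two neighbors of $Q$, and $Q$ fits between the two neighbors of all but $O(\eps n)$ of them. Exchanging $Q$ with a suitable $Q'$ lowers the number of bad junctions, a contradiction.
\end{proof}

\subsection{At most one bipartite side}

Here the scheme has kind II, or it has kind III and $B$ is a clique side. Put each $x\in X$ on a side where it has the fewest neighbors, and compute surpluses for this bipartition of $V$. Each $x\in X$ has at least $3q/2-O(\xi n)$ neighbors on the opposite side. Classes will always refer to vertices outside $X$.

\emph{Step 1: a parity switch.} This step is used only when $A$ is a bipartite side. In that case, either $X$ is nonempty or there is an illegal edge. Otherwise, the minimum degree would give $|A_i|\leq q$ and $|B_j|\leq q-1$, which is impossible. So some vertex $z$ has a neighbor in each of the four classes. By its degree, it has at least $q/3$ neighbors in three of them, and we may name the classes so that $A_2$ is one of these.

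Starting in the remaining class, greedily choose neighbors $a_1\in A_1$, $a_2,a_2'\in A_2$, $b_1\in B_1$, and $b_2\in B_2$ of $z$ such that all six edges between the $a$'s and the $b$'s are present. Add the faces
\begin{equation}\label{eq-switch}
[z,a_1,b_1],\quad[z,b_1,a_2],\quad[z,a_2,b_2],\quad[z,b_2,a_2'],
\end{equation}
and make no other use of these six edges in Steps 2--5. We may later exchange $b_1$ and $b_2$ in \eqref{eq-switch}. This preserves the endpoints of the link path at $z$. It also leaves the other five vertices open, as in the proof of Lemma \ref{lem-patch}(b).

\emph{Step 2: edges inside $X$.} Add the first face, avoiding the vertices of Step 1. For each edge $xx'$ in $X$, some class contains at least $q/3$ common neighbors $w$ such that $\{x,x',w\}$ meets both sides. Using fresh edges, add faces $[x,x',w]$ and $[x',x,w']$ with $w,w'$ in this class. This uses $O(\xi n)$ edges at each vertex of $X$. Now each link path at a vertex of $X$ has both endpoints in one class, except that the path from Step 1 has both endpoints in $A$.

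\emph{Step 3: closing $X$.} Let $x\in X$. We first equalize the numbers of link paths with endpoints on the two sides. Let $d$ be the number of neighbors of $x$ on the side with more paths. Then $3q/2-O(\xi n)\leq d\leq2q+O(\xi n)$, and the excess number of paths is at most $2d-3q+O(\xi n)$.

Set aside $\lceil q/20\rceil$ isolated vertices of the link in each class of that side. The other isolated vertices on that side number at least $d-0.2q$, and the fresh legal edges among them form a graph of minimum degree at least $d-1.2q$. A graph of order $p$ and minimum degree $\delta$ contains a linear forest with $\min\{2\delta,p-1\}$ edges: add $\max\{0,p-2\delta\}$ universal vertices and apply Dirac's theorem. So our graph has a linear forest whose number of edges is exactly the excess. Direct its paths, and add $[x,u,v]$ for each of its arcs $uv$ in order. By Lemma \ref{lem-patch}(a), all vertices stay open.

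Now close $x$ by Lemma \ref{lem-word}, with a word that alternates between the two sides. Unless both sides are clique sides, the two groups are simply the sides.

If both are clique sides, we use the four classes as groups. Each link path has both endpoints in one class, and each class has at least one path. Choose a nonnegative integer $2\times2$ matrix $(t_{ij})$ with at most one zero entry, whose row and column sums are the numbers of paths in $A_1,A_2$ and in $B_1,B_2$. For the word, take an Euler circuit of the digraph with $t_{ij}$ arcs in each direction between $A_i$ and $B_j$.

All the new triangles meet both sides, unless the forest lies on the side of $x$. In that case $x$ has $d\pm O(\xi n)$ neighbors on each side, the forest has $O(\xi n)$ edges, and
$$b(x)\geq\tfrac13(2d-3q)+(2q-d)-O(\xi n)\geq q/4.$$
Apply \eqref{eq-budget} to the set of such $x$. Since the first face has surplus less than $1$, we get $\sur(D)>-1$ after all of $X$ is closed. Hence $\sur(D)\geq0$.

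\emph{Step 4: illegal edges.} Each illegal edge lies inside a side. By Lemma \ref{lem-patch}(c), we can cover each uncovered illegal arc by a triangle whose third vertex is in the first class of the other side. This does not change $\sur(D)$.

\emph{Step 5: using up the surplus.} The model has $\Omega(\beta n^3)$ triangles inside one side. In kind III, they lie in $B_1$. In kind II, let $t(u)$ and $t(uv)$ count the triangles inside $A$ on a vertex and on an edge. For an edge $uv$ inside $A$, count the walks of length $4$ from $u$ to $v$ according to whether the middle vertex is adjacent to $u$, to $v$, or to neither. This gives
$$\beta n^3\leq2n\bigl(t(u)+t(v)\bigr)+n^2\bigl(t(uv)+O(\eps n)\bigr),$$
and summing over the edges proves the claim.

We have $\sur(D)=O(\eps n^2)$. Greedily add $\sur(D)$ of these triangles, each with three fresh edges, avoiding vertices already chosen $\sqrt\eps n$ times. These restrictions exclude only $O(\sqrt\eps n^3)$ triangles. Now $\sur(D)=0$.

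\emph{Step 6: divisibility.} Write $e(P,Q)$ for the number of arcs of $D$ from $P$ to $Q$. Suppose first that neither side is bipartite. Then $e(A_i,B_j)=e(B_j,A_i)$ for all classes on opposite sides. In kind II this follows from balance. In kind III it holds because the first face, each closing in Step 3, and the two triangles on each illegal edge all cover equally many arcs in the two directions.

Subtract from $\tau(D)$ the types of $e(A_i,B_j)$ triangles $[A_i,A_i,B_j]$, for all $i,j$. The remainder is supported inside the classes, and its entries sum to zero because $\sur(D)=0$. The differences $[A_i,A_i,B_j]-[B_j,B_j,A_i]$ generate all such integer vectors. So $D$ is divisible.

Now suppose that $A$ is a bipartite side. Put
$$\alpha_j=\tfrac12\bigl(e(A_2,B_j)+e(B_j,A_1)-e(B_j,B_j)\bigr).$$
The exchange in \eqref{eq-switch} changes $2\alpha_1$ by $1$ and does not change the surplus, so we may assume that $\alpha_1$ is an integer. For $j=1,2$, take the following types with the following coefficients:
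$$\begin{array}{ll}
{[A_1,A_2,B_j]}:\ \alpha_j, & {[A_2,A_1,B_j]}:\ \alpha_j+e(A_1,B_j)-e(B_j,A_1),\\[2pt]
{[B_j,B_j,A_1]}:\ e(B_j,A_1)-\alpha_j,\qquad & {[B_j,B_j,A_2]}:\ e(A_2,B_j)-\alpha_j.
\end{array}$$
By balance at $B_j$, this combination agrees with $\tau(D)$ on all types that meet $B$. The difference is supported between $A_1$ and $A_2$, is balanced, and has surplus zero, so it vanishes. In particular, $\alpha_1+\alpha_2=e(A_1,A_2)$. Thus $\alpha_2$ is also an integer, and $D$ is divisible.

\subsection{Two bipartite sides}

Here $G$ is close to a complete $4$-partite graph, and there are three surpluses to control. Index the classes as $V_i$ for $i\in\Z_2^2$, and add each $x\in X$ to a class where it has the fewest neighbors. Throughout, $j,k,l$ denote the three nonzero elements of $\Z_2^2$ in some order. Let $\sur_l$ and $b_l$ refer to the bipartition with side $V_0\cup V_l$.

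Call an arc \emph{internal} if its ends are in the same class. Then $\sum_l\sur_l(D)$ is the number of internal arcs of $D$. A triangle that meets three classes has all three surpluses zero. A triangle with two vertices in $V_i$ and one in $V_{i+l}$ has $\sur_l=1$ and the other two surpluses zero. We say that it is \emph{charged} to $l$.

For $x\in X\cap V_i$ and $h\in\Z_2^2$, let $d_h$ be its number of neighbors in $V_{i+h}\setminus X$. Up to errors $O(\xi n)$, we have $d_0\leq d_j\leq q$ and $\sum_hd_h=d(x)\geq3q$, and also
$$b_l(x)=\tfrac13(d(x)-3q)+(2q-d_j-d_k).$$
With the same errors, these imply
\begin{gather}
d_j\geq q/2,\qquad d_j+d_k\geq4q/3,\label{eq-deg}\\
d_0+d_l-d_j-d_k\leq\min\bigl\{\tfrac12b_l(x),\ 3b_l(x)-q,\ 2d_0-q\bigr\}.\label{eq-three}
\end{gather}
For the first bound in \eqref{eq-three}, the left side is at most both $q-d_j$ and $q-d_k$. For the other two, write it as $d(x)-2(d_j+d_k)$ and as $2d_0+2d_l-d(x)$.

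Let $Y_l$ be the set of $x\in X$ with $b_l(x)\geq\eps n/100$. Each $x\in X$ is in at least two of these sets. Otherwise, $d_j+d_k+d_l\geq3q-\eps n/50-O(\xi n)$. Since $d_0\geq\eps n/10$, we would then have $\frac13(d(x)-3q)>\eps n/100$, putting $x$ in all three.

\emph{Step 1: edges inside $X$.} Add the first face. Cover both arcs of each edge $xx'$ in $X$ by triangles whose third vertices are outside $X$ and lie in one class. By \eqref{eq-deg}, among any two classes containing neither $x$ nor $x'$, one has at least $q/4$ common neighbors of $x$ and $x'$. So if $x,x'$ are in different classes, we can do this with no charge. If they are in the same class, we can charge both triangles to some $l$ with $x\in Y_l$. At most $2|X||Y_l|$ triangles are charged to $l$.

For $x\in X\cap V_i$, let $p_h(x)=d_h\pm O(\xi n)$ be the number of its link paths with endpoints in $V_{i+h}$. Put
$$\lambda_l(x)=\max\{0,\ p_0+p_l-p_j-p_k+1\}.$$
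By \eqref{eq-three}, we have $\lambda_l(x)\leq b_l(x)/2+O(\xi n)$, and $\lambda_l(x)=0$ unless $x\in Y_l$. Apply \eqref{eq-budget} to $Y_l$. Since $\xi\ll\eps$ and $\sur_l(D)$ is an integer, we obtain
\begin{equation}\label{eq-inv}
\sur_l(D)\geq\sum_{x\in X\text{ open}}\lambda_l(x)\qquad\text{for each }l.
\end{equation}
We also have
\begin{equation}\label{eq-sum}
\sum_l\lambda_l(x)\leq2p_0(x).
\end{equation}
To see this, note that the left sides of \eqref{eq-three} for $l$ and $j$ sum to $2d_0-2d_k\leq0$. So all but the largest $\lambda_l(x)$ are $O(\xi n)$. The largest is at most $\max\{0,2p_0-q+O(\xi n)\}$, and $p_0\geq\eps n/20$.

\emph{Step 2: closing $X$.} We close the vertices $x\in X$ in turn while maintaining \eqref{eq-inv}. Choose integers $c_l$ with sum $2p_0(x)$ such that
$$\lambda_l(x)\leq c_l\leq\sur_l(D)-\sum_{x'\in X\setminus\{x\}\text{ open}}\lambda_l(x').$$
These intervals are nonempty by \eqref{eq-inv}, and their lower ends sum to at most $2p_0(x)$ by \eqref{eq-sum}. Each open $x'\in X$ is on $2p_0(x')$ uncovered internal arcs, all with their other end outside $X$. So by \eqref{eq-sum} again, the upper ends sum to at least $2p_0(x)$. Hence the $c_l$ exist.

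Form a multigraph on $\Z_2^2$ with $c_l$ edges between $0$ and $l$, and $c_l-(p_0+p_l-p_j-p_k)\geq1$ edges between $j$ and $k$. It is connected, and each vertex $h$ has degree $2p_h$. Use an Euler circuit as the word in Lemma \ref{lem-word}. The three nonzero groups are large by \eqref{eq-deg}. This closes $x$ and charges exactly $c_l$ triangles to $l$, so \eqref{eq-inv} still holds.

\emph{Step 3: illegal edges.} The remaining internal arcs are exactly the arcs of the illegal edges of $G-X$. There are $\sum_l\sur_l(D)$ of them, and each term of this sum is a nonnegative integer. Cover them using Lemma \ref{lem-patch}(c), charging exactly $\sur_l(D)$ triangles to each $l$. Now $D$ is legal and all three surpluses are zero.

\emph{Step 4: divisibility.} Subtract from $\tau(D)$ integer multiples of the types $[V_0,V_j,V_k]$ so as to cancel all arcs that avoid $V_0$. By balance, the remainder has equal entries for $V_0V_j$ and $V_jV_0$. Since the three surpluses vanish, all six of these entries are equal. So the remainder is an integer multiple of
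$$[V_0,V_j,V_k]+[V_0,V_k,V_l]+[V_0,V_l,V_j]-[V_j,V_k,V_l],$$
and $D$ is divisible. This completes the proof of Theorem \ref{thm-main}(a).\qed

\subsection{Sharpness and consequences}

The example for part (b) is the usual extremal construction for triangle decompositions, which goes back to Graham (see \cite{DP}).

\begin{proof}[Proof of Theorem \ref{thm-main}(b)]
Let $\delta=\lceil3n/4\rceil-1\leq(3n-1)/4$. Add nearly regular graphs to the two sides of $K_{\lfloor n/2\rfloor,\lceil n/2\rceil}$ to obtain a graph with minimum degree $\delta$ and $n\delta/2+O(1)$ edges. By adding at most five more edges, we can ensure that $|E|\equiv3n\pmod6$. The Euler lower bound of this graph is at most $n^2/16-n/2-n/48+O(1)$. However, the faces of an embedded bipartite graph have length at least $4$, so the complete bipartite subgraph already has genus at least $n^2/16-n/2-O(1)$.
\end{proof}

\begin{corollary}\label{cor-non}
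For all sufficiently large $n$, every graph $G=(V,E)$ on $n$ vertices with minimum degree at least $3n/4$ has nonorientable genus $\lceil(|E|-3n+6)/3\rceil$.
\end{corollary}
\begin{proof}
The lower bound comes from Euler's formula. For the upper bound, choose $r\in\{0,1,2\}$ with $3\mid|E|+r$, and choose $h\in\{1,2\}$ so that $n-(|E|+r)/3+h$ is even.

In the copy of $K_{9,9,9}$ containing the first face, choose $h$ sequences $(v_i)_{i\in\Z_9}$ that cycle through the three parts and are disjoint from each other and from that face. For each sequence, the triangles $v_iv_{i+1}v_{i+2}$ form a M\"obius band with boundary $v_0v_2v_4\cdots v_7$. Delete its nine interior edges from $G$, and add its boundary as a face at the same time as the first face.

For each band, the arcs removed from $D$ have the same type vector as nine admissible triangles. So no surplus changes, and the construction above goes through unchanged. By the choice of $h$ and \eqref{eq-parity}, it gives an orientable embedding of the smaller graph. Replace the $h$ faces of length $9$ by the M\"obius bands. The result is a nonorientable embedding of $G$ whose faces are triangles except for one of length $3+r$. Its genus is $(|E|+r-3n+6)/3$.
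\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-crossing}]
Greedily choose $t$ edge-disjoint copies of $K_4$ in $K_n$, with each vertex in $O(\sqrt c\,n)$ of them. In each copy, say on $u,v,x,y$, delete the edge $xy$ and add the faces $[u,v,x]$ and $[v,u,y]$. All vertices are open by Lemma \ref{lem-patch}(a), and the fresh edges form an $(O(\sqrt c),1/20)$-model of kind I.

The remaining graph has $3n-6+6g$ edges. So for small $c$, Theorem \ref{thm-complete} and \eqref{eq-parity} extend the patch to a triangular embedding in the surface of genus $g$. Draw each deleted edge $xy$ through its own two triangles, crossing only $uv$. This drawing has $t$ crossings, which matches Kainen's bound.
\end{proof}

\section{Conclusion}

For large graphs, minimum degree $3n/4$ is exactly what is needed to force the genus to equal the Euler lower bound. The extremal examples are those of the triangle decomposition problem, so asking for a single rotation at each vertex does not raise the threshold.

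Our method gives no useful value of $n_0$. Explicit constructions such as those of Sun \cite{Sun-Matching} therefore remain necessary for small graphs. Theorem \ref{thm-main} shows that only finitely many graphs $K(n,t)$ fail to attain the Euler lower bound, and it would be interesting to list them. We have also made no attempt to optimize the constant in Theorem \ref{thm-crossing}. What is the smallest genus, as a function of $n$, for which Kainen's bound for $K_n$ is tight?

\end{document}
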